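\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\swapnumbers \numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}

\DeclareMathOperator{\UW}{UW}
\DeclareMathOperator{\FR}{FillRad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mesh}{mesh}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Int}{Int}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}

\begin{document}

\title[Urysohn width and filling radius]{On Guth's question about the Urysohn width and the filling radius}
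\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every complete orientable Riemannian manifold $M$ of dimension $n\ge 3$ satisfies
$$\UW_{n-1}(M)\le 4\FR(M)$$
and that the constant $4$ is optimal for each $n$. On a closed non-orientable manifold of dimension $n\ge 3$ the ratio of the Urysohn width to the filling radius can always be made arbitrarily large. This answers a question of Guth.
\end{abstract}

\maketitle \tableofcontents

\section{Introduction}

In his work on the systolic inequality~\cite{Gr1} Gromov measured the thickness of a Riemannian $n$-manifold $M$ in two ways. The filling radius $\FR(M)$ tells how much $M$ has to be thickened before its fundamental class dies. The Urysohn width $\UW_{n-1}(M)$ tells how small the fibers of a map from $M$ to an $(n-1)$-dimensional polyhedron can be. Gromov observed that
\begin{equation}\label{easy}
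2\FR(M)\le \UW_{n-1}(M).
\end{equation}
He bounded the filling radius by $C_n\vol(M)^{1/n}$ and asked for the same bound on the width. It was obtained three decades later by Guth, who pointed out that no converse to~(\ref{easy}) was known:

\begin{question}[Guth~{\cite[Introduction]{Gu3}}]\label{guth}
Is $\UW_{n-1}(M)$ bounded by a constant multiple of $\FR(M)$? Or is there a closed $n$-manifold $M$ with a sequence of metrics $g_j$ such that
$$\UW_{n-1}(M,g_j)/\FR(M,g_j)\to\infty\,?$$
\end{question}

Guth expected the second alternative. The known upper bounds on the width in terms of volume~\cite{Gu3},\cite{LLNR},\cite{Pa},\cite{Na} use the volume hypothesis directly and do not pass through the filling radius. Nabutovsky, Rotman, and Sabourau~\cite{NRS} showed that a small filling radius yields a map with small fibers. However, their map is defined on a pseudomanifold that maps to $M$ with degree one, and not on $M$ itself.

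The closest earlier result is due to Dranishnikov~\cite[Theorems 2.3 and 4.2]{Dr}. He proved that the universal cover of a closed oriented $n$-manifold has finite $(n-1)$-width exactly when its fundamental class vanishes in integral coarse homology. His idea was to run obstruction theory with a restricted class of cochains and to kill the obstruction by Poincar\'e duality. The restriction is formulated in terms of the deck group, and the argument gives no estimate of the width.

In this paper we carry out that idea without a group. We require the value of a cochain on a cell to lie in a subgroup determined by the position of the cell. The outcome is the inequality
$$\UW_{n-1}(M)\le 4\FR(M)$$
for all complete orientable manifolds of dimension $n\ge 3$ (Theorem~\ref{main}). The constant cannot be improved in any dimension (Theorem~\ref{sharp}). In particular, for closed orientable manifolds of dimension at least three the width estimates of~\cite{Gu3} follow from the older filling radius estimates of~\cite{Gr1} and~\cite{Gu2}.

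The filling radius of a non-orientable manifold is defined with $\Z_2$ coefficients, and here Guth's expectation turns out to be right. Every closed non-orientable manifold of dimension $n\ge 3$ carries metrics with bounded filling radius and arbitrarily large width. The same happens on orientable manifolds once a single prime is inverted in the coefficients (Theorem~\ref{torsion}).

The last section deals with surfaces, where a classical argument gives a bound depending on the genus. It completes the answer to Question~\ref{guth} for every closed manifold: {\em the ratio $\UW_{n-1}/\FR$ is bounded on the space of metrics on $M$ if and only if $M$ is orientable or $n\le 2$.} We do not know whether one constant serves orientable surfaces of all genera.

\section{Urysohn width and filling radius}

All manifolds are smooth, connected, and without boundary, and all Riemannian metrics are complete. By a {\em cover} we mean a locally finite indexed cover $\cU=\{U_i\}_{i\in I}$ by nonempty open sets such that $\mesh\cU=\sup_i\diam U_i$ is finite.

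\begin{defin}
The {\em Urysohn width} $\UW_k(M)$ is the infimum of $\mesh\cU$ over all covers of $M$ of multiplicity at most $k+1$. The {\em macroscopic dimension} $\dim_{mc}M$ is the least $k$ with $\UW_k(M)<\infty$.
\end{defin}

Equivalently, $\UW_k(M)$ is the infimum of those $w$ for which $M$ has a proper map to a $k$-dimensional simplicial complex with all fibers of diameter at most $w$ (cf.~\cite{Gr2},\cite{Gu3}).

We embed $M$ isometrically in $\ell^\infty(M)$ by $x\mapsto d(x,\cdot)-d(x_0,\cdot)$ and write $M_r$ for the open $r$-neighborhood of the image.

\begin{defin}\cite{Gr1}
Let $M$ be oriented over a commutative ring $R$. The {\em filling radius} $\FR(M;R)$ is the infimum of those $r$ for which the fundamental cycle of $M$ bounds a singular $R$-chain in $M_r$. For noncompact $M$ the chain may be infinite, provided each bounded set meets only finitely many of its simplices. The symbol $\FR(M)$ refers to $R=\Z$ if $M$ is orientable and to $R=\Z_2$ otherwise.
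\end{defin}

In both definitions $\inf\emptyset=\infty$. Our main result is proved at the end of the next section.

\begin{thm}\label{main}
For every complete orientable Riemannian manifold $M$ of dimension $n\ge 3$,
$$2\FR(M)\le\UW_{n-1}(M)\le 4\FR(M).$$
\end{thm}

\subsection{Nerves and carriers}
The nerve $N(\cU)$ of a cover of $M$ is a locally finite complex. We identify a simplex $\sigma$ of the nerve with its set of vertices and put $U_\sigma=\bigcap_{i\in\sigma}U_i$. A {\em projection} is a map $\kappa:M\to N(\cU)$ whose $i$-th barycentric coordinate $\kappa_i$ vanishes outside $U_i$ for every $i$. Projections are proper, and any two of them are properly homotopic by the linear homotopy.

There are arbitrarily fine triangulations $T$ of $M$ such that the closed star of each vertex $v$ lies in some member $U_{f(v)}$ of $\cU$. The assignment $v\mapsto f(v)$ extends to a {\em simplicial projection} $f:T\to N(\cU)$, and
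\begin{equation}\label{inside}
e\subset U_{f(e)}\quad\text{for every simplex $e$ of $T$.}
\end{equation}
Simplices are always closed.

A {\em carrier} from a complex $K$ to a space $Z$ assigns to each simplex $e$ a contractible subspace $C(e)\subset Z$ so that $C(e')\subset C(e)$ for $e'\subset e$. By induction on skeleta there is a map $K\to Z$ taking each $e$ into $C(e)$, and any two such maps are homotopic.

\subsection{Inessential covers}
We call a cover $\cU$ of an $R$-oriented $n$-manifold {\em $R$-inessential} if $\kappa_*[M]=0$ in the locally finite homology group $H_n^{lf}(N(\cU);R)$. This group can be computed with infinite simplicial chains. The following is a variant of the known description of the filling radius by Rips complexes (see~\cite{LMO}).

\begin{prop}\label{nerve}
The number $2\FR(M;R)$ is the infimum of $\mesh\cU$ over all $R$-inessential covers $\cU$ of $M$.
\end{prop}
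\begin{proof}
Let $\cU$ be $R$-inessential with $\mesh\cU<2r$. Let $a_i\in\ell^\infty(M)$ be the average of the pointwise supremum and the pointwise infimum of the functions in $U_i$. Then $\|a_i-x\|<r$ for all $x\in U_i$. Extend $i\mapsto a_i$ linearly to a map $a:N(\cU)\to\ell^\infty(M)$. It takes a simplex $\sigma$ into the open $r$-ball about any point of $U_\sigma$. Hence its image lies in $M_r$, and a bounded set meets the images of only finitely many simplices. The segment from $x\in M$ to $a\kappa(x)$ lies in the open $r$-ball about $x$. So the fundamental cycle is homologous in $M_r$ to its image under $a\kappa$, which bounds. Thus $\FR(M;R)\le r$.

Conversely, let $\FR(M;R)<r$ and $\epsilon>0$. Take a maximal $\epsilon$-separated set $S\subset M$. Let $\cU$ consist of the open $\epsilon$-neighborhoods in $M$ of all nonempty subsets of $S$ of diameter at most $2r+2\epsilon$. This is a cover with $\mesh\cU\le 2r+4\epsilon$, and every subset of $M$ of diameter at most $2r$ lies in one of its members.

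For $u\in M_r$ the set $A(u)=\{x\in M\mid \|u-x\|\le r\}$ is nonempty and has diameter at most $2r$. Therefore the open sets
$$\Omega_i=\{u\in M_r\mid \dist(u,M\setminus U_i)>r\}=\{u\in M_r\mid A(u)\subset U_i\}$$
cover $M_r$. They are bounded, and a bounded set meets finitely many of them. If $u\in\bigcap_{i\in\sigma}\Omega_i$, then $A(u)\subset U_\sigma$, so $\sigma$ is a simplex of $N(\cU)$. Thus a partition of unity subordinate to $\{\Omega_i\}$ defines a map $F:M_r\to N(\cU)$ under which compact sets have bounded preimages. Since $\Omega_i\cap M\subset U_i$, the restriction $F|_M$ is a projection. The map $F$ takes a filling of $M$ to a locally finite chain, so $\cU$ is $R$-inessential.
\end{proof}

\section{Controlled obstruction theory}

In this section $M$ is an oriented $n$-manifold with $n\ge 3$. The $n$-simplices of a triangulation $T$ of $M$ carry the orientation of $M$.

\subsection{Primary obstruction to a controlled extension}
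Fix a cover $\cV=\{V_i\}_{i\in I}$ of $M$. For a simplex $e$ of $T$ consider the finite set
$$J(e)=\{i\in I\mid e\cap V_i\ne\emptyset\}.$$
Let $Y(e)$ be the $(n-1)$-skeleton of the full simplex with vertex set $J(e)$. Then $Y(e')\subset Y(e)$ for $e'\subset e$, and $Y=\bigcup_eY(e)$ is a locally finite complex of dimension at most $n-1$.

The group $L=H_{n-1}(Y;\Z)$ is just the group of simplicial $(n-1)$-cycles of $Y$, so it contains each $L(e)=H_{n-1}(Y(e);\Z)$ as a subgroup. The complex $Y(e)$ is $(n-2)$-connected. Since $n\ge 3$, the Hurewicz theorem gives an isomorphism
\begin{equation}\label{hur}
\pi_{n-1}(Y(e))\cong L(e).
\end{equation}

\begin{defin}
A map $f$ from a subcomplex of $T$ to $Y$ is {\em controlled} if $f(e)\subset Y(e)$ for every simplex $e$ of that subcomplex. A cochain $\Psi\in C^k(T;L)$ is {\em controlled} if $\Psi(e)\in L(e)$ for every $k$-simplex $e$.
\end{defin}

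Controlled cochains take the place of the coarsely equivariant cochains of~\cite{Dr}. A controlled map $f:T^{(n-1)}\to Y$ has the obstruction cochain $C_f\in C^n(T;L)$ given by $C_f(e)=f_*[\partial e]\in L(e)$.

\begin{prop}\label{obstruction}
If $C_f=\delta\Psi$ for a controlled cochain $\Psi$, then there is a controlled map $g:M\to Y$.
\end{prop}
\begin{proof}
Put $g=f$ on $T^{(n-2)}$. Let $b$ be an oriented $(n-1)$-simplex. By~(\ref{hur}) the class $\Psi(b)$ is represented by a sphere in $Y(b)$. Hence we can extend $f|_{\partial b}$ to a map $g:b\to Y(b)$ so that the singular cycle $f|_b-g|_b$ represents $\Psi(b)$. For an $n$-simplex $e$ we now have $g(\partial e)\subset Y(e)$ and
$$g_*[\partial e]=C_f(e)-\Psi(\partial e)=0$$
in $L$, and therefore in its subgroup $L(e)$. By~(\ref{hur}) the map $g|_{\partial e}$ extends to a map $e\to Y(e)$.
\end{proof}

The Hurewicz theorem is used in a related way by Berdnikov and Isley~\cite{BI} to estimate the $(n-1)$-width of connected sums.

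\subsection{Local Poincar\'e duality}
The next lemma is a cochain form of the isomorphism $H^n_c(V)\cong H_0(V)$. This is where the orientation is used.

\begin{lemma}\label{duality}
Let $V\subset M$ be open and connected. Let $w$ be an integral $n$-cochain supported on finitely many $n$-simplices, all of which meet $V$. If $\sum_ew(e)=0$, then $w=\delta u$ for an integral cochain $u$ supported on finitely many $(n-1)$-simplices, all of which meet $V$.
\end{lemma}
\begin{proof}
Call two $n$-simplices adjacent if they have a common $(n-1)$-face that meets $V$. Adjacency generates an equivalence relation on the $n$-simplices that meet $V$. Since $M$ is a manifold, the $n$-simplices containing a given point $x\in V$ are connected to one another through $(n-1)$-faces containing $x$. So they lie in one equivalence class. This class is a locally constant function of $x$, and hence there is only one class.

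It follows that $w$ is an integral combination of cochains $1_e-1_{e'}$ with $e$ and $e'$ adjacent. Such simplices induce opposite orientations on their common face $b$, so $1_e-1_{e'}=\pm\delta 1_b$.
\end{proof}

\begin{thm}\label{two-covers}
Let $\cU=\{U_i\}_{i\in I}$ and $\cV=\{V_i\}_{i\in I}$ be covers of $M$ with $U_i\subset V_i$ for all $i$. Suppose that

(1) $\cU$ is $\Z$-inessential;

(2) for each $n$-simplex $\sigma$ of $N(\cU)$ the set $U_\sigma$ lies in a single component of $V_\sigma$.

Then $\UW_{n-1}(M)\le\mesh\cV$.
\end{thm}
\begin{proof}
Let $\epsilon>0$. Choose a triangulation $T$ with simplices of diameter less than $\epsilon$ and a simplicial projection $f:T\to N(\cU)$. We regard $N(\cU)$ and $Y$ as subcomplexes of the full simplex on $I$. By~(\ref{inside}) the vertices of $f(e)$ belong to $J(e)$. So $f$ restricts to a controlled map $T^{(n-1)}\to Y$, and
$$C_f(e)=\partial f_\#(e),$$
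where $f_\#$ is the induced map of simplicial chains.

By (1) there is an equality of possibly infinite chains
\begin{equation}\label{filling}
\sum_ef_\#(e)=\sum_\tau c_\tau\,\partial\tau,\qquad c_\tau\in\Z,
\end{equation}
where $e$ runs over the $n$-simplices of $T$ and $\tau$ over the $(n+1)$-simplices of $N(\cU)$. For each $\tau$ choose an $n$-simplex $e_\tau$ of $T$ that meets $U_\tau$. Then $\tau\subset J(e_\tau)$, so a given $e$ is chosen only finitely many times. Define integers $w_\sigma(e)$ by
\begin{equation}\label{w}
f_\#(e)-\sum_{\tau:\,e_\tau=e}c_\tau\,\partial\tau=\sum_\sigma w_\sigma(e)\,\sigma,
\end{equation}
where $\sigma$ runs over the $n$-simplices of $N(\cU)$, each with a fixed orientation.

Fix $\sigma$. If $w_\sigma(e)\ne0$, then either $f(e)=\sigma$, or $e=e_\tau$ for some $\tau\supset\sigma$. In both cases $e$ meets $U_\sigma$. As $U_\sigma$ is bounded, the cochain $w_\sigma$ has finite support. Comparing the coefficients of $\sigma$ in~(\ref{filling}) we get $\sum_ew_\sigma(e)=0$. By (2) and Lemma~\ref{duality}, $w_\sigma=\delta u_\sigma$, where $u_\sigma$ is supported on $(n-1)$-simplices that meet $V_\sigma$.

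For an oriented $(n-1)$-simplex $b$ of $T$ set
$$\Psi(b)=\sum_\sigma u_\sigma(b)\,\partial\sigma .$$
If $u_\sigma(b)\ne 0$, then $\sigma\subset J(b)$ and so $\partial\sigma\in L(b)$. Hence the sum is finite and $\Psi$ is a controlled cochain. Applying $\partial$ to~(\ref{w}) we obtain
$$\delta\Psi(e)=\sum_\sigma w_\sigma(e)\,\partial\sigma=\partial f_\#(e)=C_f(e).$$

Proposition~\ref{obstruction} now gives a controlled map $g:M\to Y$. Let $g_i$ be its barycentric coordinates. The nonempty sets among $\{g_i>0\}$ form a locally finite open cover of multiplicity at most $n$. If $x\in e$ and $g_i(x)>0$, then $e$ meets $V_i$. So each of these sets has diameter at most $\mesh\cV+2\epsilon$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
The nerve of a cover of multiplicity at most $n$ has no $n$-simplices, so such a cover is inessential. Thus Gromov's inequality~(\ref{easy}) follows from Proposition~\ref{nerve}.

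Let $\FR(M)<r$. By Proposition~\ref{nerve} there is a $\Z$-inessential cover $\cU$ with $\mesh\cU<2r$. The open $r$-neighborhoods $V_i$ of the sets $U_i$ in $M$ form a cover $\cV$ with $\mesh\cV\le 4r$. Let $x,y\in U_\sigma$. Every point of a minimizing geodesic from $x$ to $y$ is at distance less than $r$ from $x$ or from $y$. Hence this geodesic lies in $V_\sigma$. Theorem~\ref{two-covers} applies and gives $\UW_{n-1}(M)\le 4r$. \qed

\medskip

For $n\ge3$ this frees the characterization in~\cite{Dr} from the group action. No bounded geometry is assumed either.

\begin{cor}
A complete orientable manifold $M$ of dimension $n\ge3$ has $\dim_{mc}M<n$ if and only if $\FR(M)<\infty$.
\end{cor}

The width also inherits the monotonicity of the filling radius, up to a factor of two.

\begin{cor}
Let $M\to M'$ be a $1$-Lipschitz map of degree one between closed oriented $n$-manifolds, $n\ge 3$. Then $\UW_{n-1}(M')\le 2\UW_{n-1}(M)$.
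\end{cor}
\begin{proof}
The map extends coordinatewise to a $1$-Lipschitz map $\ell^\infty(M)\to\ell^\infty(M')$. Hence $\FR(M')\le\FR(M)$, and we apply Theorem~\ref{main} to both manifolds.
\end{proof}

\section{Sharpness of the constant}

The gap between the two bounds in Theorem~\ref{main} is the price of making the sets $U_\sigma$ connected. In this section we show that it cannot be narrowed.

\begin{thm}\label{sharp}
For every $n\ge 2$ and $0<\epsilon<1$ there is a closed oriented Riemannian $n$-manifold $M$ with
$$2\FR(M)\le 1+3\epsilon\quad\text{and}\quad\UW_{n-1}(M)\ge 2-\epsilon.$$
\end{thm}

\subsection{Contraction of connected fibers}
We need a form of the fiber contraction argument of~\cite{Gr2},\cite{Gu1} that involves only connected sets.

\begin{lemma}\label{contraction}
Let $M$ be closed with $\UW_k(M)<D$, and let $h:M\to Z$ be a map. Suppose that each nonempty connected open set $V\subset M$ of diameter less than $D$ is assigned a contractible subspace $C(V)\subset Z$ containing $h(V)$, and that $C(V)\subset C(V')$ for $V\subset V'$. Then $h$ factors up to homotopy through a complex of dimension at most $k$.
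\end{lemma}
\begin{proof}
Take a cover $\cU$ of multiplicity at most $k+1$ with $\mesh\cU<D$ and a simplicial projection $f:T\to N(\cU)$. For a simplex $e$ of $T$ let $V(e)$ be the component of $U_{f(e)}$ containing $e$; see~(\ref{inside}). If $e'\subset e$, then $V(e')\supset V(e)$.

Order the finite set of pairs $(f(e),V(e))$ by declaring $(\sigma',V')\le(\sigma,V)$ when $\sigma'\subset\sigma$ and $V'\supset V$. Comparable pairs with $\sigma'=\sigma$ coincide, so the order complex $Q$ of this set has dimension at most $k$. The assignment $e\mapsto(f(e),V(e))$ preserves the order. It defines a simplicial map $\phi$ from the barycentric subdivision of $T$ to $Q$.

To a simplex of $Q$ with least element $(\sigma,V)$ assign $C(V)$. This is a carrier; let $s:Q\to Z$ be a map carried by it. The simplex $e_0\subset\dots\subset e_j$ of the barycentric subdivision lies in $e_j\subset V(e_0)$. So both $h$ and $s\phi$ take it into $C(V(e_0))$. Hence these two maps are homotopic.
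\end{proof}

\subsection{Proof of Theorem~\ref{sharp}}
Let $S$ be the boundary of the closed unit ball in $\R^{n+1}$. Triangulate the ball by a complex $W$ whose simplices have Euclidean diameter at most $1/20$. After a barycentric subdivision, every cycle of three edges bounds a $2$-simplex of $W$. Let $P=S\cup W^{(1)}$. Give $P$ the length metric $d_P$ in which $S$ has its round metric scaled by $10$ and every edge not contained in $S$ has length $1$. It has the following properties.

(a) Each simplex of $P$, and the vertex set of each simplex of $W$, has $d_P$-diameter at most $1$.

(b) If $d_P(x,y)<2$, then $|x-y|<2/5$. Indeed, a shortest path from $x$ to $y$ meets at most three open edges outside $S$, and its remaining part has Euclidean length less than $1/5$.

(c) If two disjoint edges miss $S$, then their midpoints are at $d_P$-distance at least $2$. Indeed, a path between the midpoints covers half of each edge and all of some third edge not contained in $S$.

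Replace every vertex outside $S$ by a tiny $n$-sphere and every edge not contained in $S$ by a thin tube $S^{n-1}\times[0,1]$ of length $1$. Attach the tubes to these spheres and to $S$ as in an oriented connected sum, and smooth the corners. We get a closed oriented manifold $M$ and a surjective collapsing map $q:M\to P$ with $q_*[M]=[S]$. If the spheres and tubes are small enough, then
$$|d(x,y)-d_P(q(x),q(y))|\le\epsilon\quad\text{for all }x,y\in M.$$

{\em The filling radius.} Let $\cU$ be the cover of $P$ by the open $\epsilon$-neighborhoods of the sets in (a), and let $\kappa:P\to N(\cU)$ be a projection. For a nonempty set $A$ contained in some $U_i$, let $N(A)\subset N(\cU)$ consist of the simplices $\sigma$ with $U_\sigma\cap A\neq\emptyset$. This subcomplex is a cone with apex $i$, it grows with $A$, and it contains $\kappa(A)$.

The carrier $e\mapsto N(e^{(0)})$ yields a map $s:W\to N(\cU)$. On $S$ both $s$ and $\kappa$ are carried by $e\mapsto N(e)$. Therefore $\kappa|_S$ is null-homotopic. The cover $q^{-1}\cU$ of $M$ has the nerve $N(\cU)$ and the projection $\kappa q$, so it is $\Z$-inessential. Its mesh is at most $1+3\epsilon$. Proposition~\ref{nerve} gives the first inequality.

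{\em The width.} Choose a point $z$ with $|z|<1/2$ off the $2$-skeleton of $W$, and put $Z=\R^{n+1}\setminus\{z\}$. Let $A\subset P$ be a nonempty path connected set of $d_P$-diameter less than $2$. We define a contractible set $C(A)$ with $A\subset C(A)\subset Z$.

If $A$ meets $S$, let $C(A)$ be the convex hull of the Euclidean $1/10$-neighborhood of $A$. By (b) it lies within distance $1/2$ of a point of $S$, so it misses $z$.

If $A$ misses $S$, then it is a subset of a finite graph, and by (c) it does not contain two disjoint edges. A cycle of four or more edges contains two disjoint edges, and so does the union of two different cycles of three edges. Hence either $A$ contains no cycle, and we put $C(A)=A$, or it contains exactly one cycle, which has three edges. In the second case let $C(A)$ be the union of $A$ and the $2$-simplex bounded by this cycle.

In all cases $A\subset A'$ implies $C(A)\subset C(A')$. Suppose that $\UW_{n-1}(M)<2-\epsilon$. Apply Lemma~\ref{contraction} to $q:M\to Z$ with $D=2-\epsilon$ and the sets $C(q(V))$. It gives $q_*[M]=0$ in $H_n(Z)$. This is impossible, since $[S]$ generates $H_n(Z)\cong\Z$. \qed

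\section{Non-orientable manifolds and torsion}

The proof of Theorem~\ref{main} needs a filling with integer coefficients. For universal covers, rational coefficients do not suffice by the examples of Marcinkowski~\cite{Ma}. We show that torsion makes a difference on every closed manifold of dimension at least three.

\begin{thm}\label{torsion}
Let $M$ be a closed manifold of dimension $n\ge3$, let $p$ be a prime, and let $D$ be a positive integer. There is a Riemannian metric on $M$ with
$$\UW_{n-1}(M)\ge D\quad\text{and}\quad\FR(M;R)\le 9$$
for every commutative ring $R$ such that $p$ is invertible in $R$ and $M$ is $R$-oriented.
\end{thm}

The choice $p=3$ covers $R=\Z_2$ for every $M$, and $R=\Q$ for orientable $M$.

\subsection{Monotone maps}
A surjection is {\em monotone} if all its fibers are connected. For a monotone surjection of compact metric spaces the preimage of every connected set is connected.

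\begin{thm}[Walsh~\cite{Wa}]\label{walsh}
A map from a compact connected PL manifold of dimension at least $3$ to a compact connected polyhedron is homotopic to a monotone surjection if and only if it induces an epimorphism of the fundamental groups.
\end{thm}

The idea of collapsing a manifold along a monotone map is due to Ferry and Okun~\cite{FO}. We prove the version that we need.

\begin{lemma}\label{collapse}
Let $f:M\to X$ be a monotone surjection of a closed $n$-manifold, $n\ge 3$, onto a compact polyhedron with a metric $d_X$. For every $\epsilon>0$ there are a Riemannian metric $g$ on $M$ and a finite open cover $\{W_j\}$ of $X$ such that

(1) $\diam_gf^{-1}(W_j)\le 17$ for all $j$;

(2) if $d_g(x,y)<1$, then $d_X(f(x),f(y))<\epsilon$.
\end{lemma}
\begin{proof}
Cover $X$ by finitely many connected open sets $W_j$ of diameter less than $\epsilon$. The sets $O_j=f^{-1}(W_j)$ are open and connected. Choose a Riemannian metric $g_0$, with distance $d_0$, so large that $d_0(x,y)\le1$ implies $d_X(f(x),f(y))<\epsilon$. Choose smooth closed curves $\Gamma_j\subset O_j$ such that every point of $O_j$ is within $d_0$-distance $1$ of $\Gamma_j$. Since $n\ge3$, we may take them embedded and pairwise disjoint. Let $\Gamma$ be their union.

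For small $0<\eta<1$ the closed $\eta$-neighborhoods $H_j$ of the curves $\Gamma_j$ are disjoint tubular neighborhoods, and $H_j\subset O_j$. Let $E$ be the complement of their interiors. As $\eta\to0$, the tube $H_j$ is $(1+o(1))$-bi-Lipschitz to a flat bundle of round $(n-1)$-disks over a circle. Since $n-1\ge2$, a path in $H_j$ with ends on $\partial H_j$ can be replaced by a path on $\partial H_j$ that is at most $\pi/2+o(1)$ times as long. We fix $\eta$ so small that any $x,y\in E$ are joined in $E$ by a path of $g_0$-length at most $2d_0(x,y)$.

Let $u=\chi(d_0(\cdot,\Gamma))$, where $\chi$ is smooth and nonincreasing, $\chi=1$ on $[0,\eta/2]$, and $\chi=0$ on $[\eta,\infty)$. Let $\lambda:M\to(0,1]$ be a smooth function equal to $1$ outside the $\eta/2$-neighborhood of $\Gamma$. We take it so small on $\Gamma$ that each $\Gamma_j$ has length at most $1$ in the metric
$$g=\lambda^2g_0+du^2 .$$
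Then $g=g_0$ on $E$, and every radial segment of a tube has $g$-length at most $\eta+1\le 2$.

(1) Let $x\in O_j$. If $x\notin E$, move it radially to a point $x'\in E$; otherwise put $x'=x$. Then $d_0(x',\Gamma_j)\le2$, so $x'$ is joined to $\partial H_j$ by a path in $E$ of length at most $4$. One more radial segment leads to $\Gamma_j$. Thus $d_g(x,\Gamma_j)\le 8$ and $\diam_gO_j\le17$.

(2) Consider a path from $x$ to $y$ of $g$-length less than $1$. If $\lambda=1$ along it, then $d_0(x,y)<1$ and we are done. Otherwise $u=1$ at some point of the path. The variation of $u$ along the path is less than $1$, so $u$ stays positive on it. Hence the path lies in a single $H_j$, and $f(x),f(y)\in W_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{torsion}}
Let $X$ be a triangulated Moore space obtained by attaching an $(n+1)$-cell to $S^n$ by a map of degree $p$. It is simply connected, $H_n(X;\Z)=\Z_p$, and $H_n(X;R)=R/pR=0$. By Theorem~\ref{walsh} the inclusion $S^n\to X$ is homotopic to a monotone surjection $\phi$.

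Fix a vertex $v$ of $X$ and a smooth closed $n$-ball $B\subset M$. Let $c:M\to S^n$ send the connected set $M\setminus\Int B$ to a point of $\phi^{-1}(v)$ and map $\Int B$ homeomorphically onto the complement of that point. Then $f=\phi c$ is a monotone surjection, and the homomorphism
\begin{equation}\label{nonzero}
f_*:H_n(B,\partial B;\Z)\to H_n(X,v;\Z)
\end{equation}
is nonzero. Choose $\epsilon$ so that every subset of $X$ of diameter at most $D\epsilon$ lies in the open star of a vertex. Give $M$ the metric of Lemma~\ref{collapse}.

The cover $\{f^{-1}(W_j)\}$ has the same nerve as $\{W_j\}$ and has a projection that factors through $X$. So it is $R$-inessential, and $2\FR(M;R)\le17$ by Proposition~\ref{nerve}.

Suppose that $M$ has a cover $\cU$ of multiplicity at most $n$ with $\mesh\cU<D$. Cutting minimizing geodesics into $D$ equal parts, we see from Lemma~\ref{collapse}(2) that $\diam f(U_i)\le D\epsilon$. So $f(U_i)$ lies in the open star of a vertex $v_i$. For a projection $\kappa:M\to N(\cU)$ put
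$$f'(x)=\sum_i\kappa_i(x)v_i .$$
This point lies in $X^{(n-1)}$ and in the smallest simplex containing $f(x)$. Hence the linear homotopy from $f$ to $f'$ is defined, and it is stationary on $f^{-1}(v)\supset\partial B$. Thus~(\ref{nonzero}) factors through $H_n(X^{(n-1)},v;\Z)=0$, a contradiction. \qed

\section{Surfaces}

For $n=2$ the isomorphism~(\ref{hur}) fails. A bound that depends on the surface can be obtained from the level sets of a distance function. This method goes back to Gromov and Lawson~\cite{GL}, see also~\cite[Section 4]{Gr3}. For its versions with a nontrivial first homology group compare~\cite{Gu1} and~\cite{ABG}. We include a proof in order to have the statement with $\Z_2$ coefficients.

\subsection{A bound depending on the genus}
Below $\R^2$ and $\R^3$ carry the sup-norm.

\begin{lemma}\label{winding}
Let $M$ be a closed surface and let $h:M\to\R^2$ be $1$-Lipschitz. Let $\gamma$ be a finite collection of loops whose total class in $H_1(M;\Z_2)$ is zero. If $h(\gamma)$ has odd total winding number about a point $z\notin h(\gamma)$, then $\dist(z,h(\gamma))\le 2\FR(M;\Z_2)$.
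\end{lemma}
\begin{proof}
After an arbitrarily small perturbation and a resolution of the crossings, $\gamma$ is the boundary of a compact subsurface $\Omega$. Let $a=\dist(z,h(\gamma))$, and let $\rho$ be the signed distance to $\gamma$, positive inside $\Omega$. The map $F=(h-z,\rho):M\to\R^3$ is $1$-Lipschitz. Since $\|h-z\|\ge a-|\rho|$, we have $\|F\|\ge a/2$.

The map $F$ takes $\Omega$ to the upper half-space and its complement to the lower one, and $F(\gamma)$ winds about the origin of the horizontal plane an odd number of times. By the Mayer--Vietoris sequence, $F_*[M]\ne0$ in $H_2(\R^3\setminus\{0\};\Z_2)$. A $1$-Lipschitz extension of $F$ to $\ell^\infty(M)$ has no zeros in $M_{a/2}$. So $M$ does not bound mod $2$ in $M_{a/2}$.
\end{proof}

\begin{prop}\label{surface}
Let $M$ be a closed Riemannian surface and let $m=1+\dim H_1(M;\Z_2)$. Then $\UW_1(M)\le 12m\FR(M;\Z_2)$.
\end{prop}
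\begin{proof}
Put $r=\FR(M;\Z_2)$ and fix $o\in M$ and $\epsilon>0$. Cover $\R$ with multiplicity two by open intervals of length $\epsilon$. Finitely many components of their preimages under $d(o,\cdot)$ cover $M$ with multiplicity at most two. Let $V$ be such a component, lying over $(t,t+\epsilon)$. It is enough to show that $\diam V\le m(12r+2\epsilon)$.

Assume the contrary. Since $V$ is connected, there are $s>12r+2\epsilon$ and points $y_0,\dots,y_m\in V$ with $d(y_0,y_j)=js$. Choose $a>2r$ with $6a+2\epsilon<s$. Let $\alpha_j$ be a path in $V$ from $y_0$ to $y_j$, and let $\beta_j$ be a minimizing geodesic from $o$ to $y_j$. For $1\le j,k\le m$ put
$$\gamma_j=\beta_0\alpha_j\beta_j^{-1},\qquad z_k=\bigl(-a,(k-\tfrac12)s\bigr),$$
and let $h=(h_1,h_2)=(d(o,\cdot)-t,\ d(y_0,\cdot))$.

For $0\le j\le m$ and $x\in\beta_j$ we have $|h_2(x)-js|\le d(x,y_j)<\epsilon-h_1(x)$. If $h_1(x)\ge-2a$, this is less than $s/2-a$. Hence $h(\beta_j)$ stays at distance more than $a$ from $z_k$, and it misses the horizontal ray going from $z_k$ to the right. The path $h(\alpha_j)$ lies in the half-plane $h_1>0$ and runs from height $0$ to height $js$. Thus $\dist(z_k,h(\gamma_j))\ge a$, and the winding number of $h(\gamma_j)$ about $z_k$ is odd exactly when $k\le j$.

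By the choice of $m$, some nonempty subcollection $\gamma$ of $\gamma_1,\dots,\gamma_m$ has zero total class in $H_1(M;\Z_2)$. If $k$ is the largest index occurring in it, then $h(\gamma)$ has odd winding number about $z_k$. Lemma~\ref{winding} gives $a\le2r$, a contradiction.
\end{proof}

\subsection{The answer to Guth's question}

\begin{thm}
Let $M$ be a closed $n$-manifold, $n\ge1$. The ratio $\UW_{n-1}(M,g)/\FR(M,g)$ is bounded over all Riemannian metrics $g$ on $M$ if and only if $M$ is orientable or $n\le 2$.
\end{thm}
\begin{proof}
For $n\ge3$ apply Theorem~\ref{main} if $M$ is orientable, and Theorem~\ref{torsion} with $p=3$ and $R=\Z_2$ if it is not. For $n=2$ apply Proposition~\ref{surface} and the inequality $\FR(M;\Z_2)\le\FR(M)$, which follows by reducing a filling mod $2$. For $n=1$ the metric is unique up to scale and isometry.
\end{proof}

In each dimension $n\ge3$ the supremum of this ratio over all closed orientable manifolds equals $4$. For $n=2$ Theorem~\ref{sharp} shows that it is at least $4$, and the following remains open.

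\begin{problem}
{\em Is there a constant $C$, independent of the genus, such that $\UW_1(M)\le C\FR(M)$ for all closed orientable Riemannian surfaces $M$?}
\end{problem}

\begin{thebibliography}{LLNR}

\bibitem[ABG]{ABG} H. Alpert, A. Balitskiy, L. Guth, {\em Macroscopic scalar curvature and codimension 2 width}, J. Topol. Anal. 16 (2024), 979--987.

\bibitem[BI]{BI} A. Berdnikov, B. Isley, {\em Urysohn width and surgeries}, arXiv:2602.15565.

\bibitem[Dr]{Dr} A. Dranishnikov, {\em On Gromov's positive scalar curvature conjecture for duality groups}, arXiv preprint, December 2013.

\bibitem[FO]{FO} S. Ferry, B. Okun, {\em Approximating topological metrics by Riemannian metrics}, Proc. Amer. Math. Soc. 123 (1995), 1865--1872.

\bibitem[Gr1]{Gr1} M. Gromov, {\em Filling Riemannian manifolds}, J. Differential Geom. 18 (1983), 1--147.

\bibitem[Gr2]{Gr2} M. Gromov, {\em Width and related invariants of Riemannian manifolds}, Ast\'erisque 163--164 (1988), 93--109.

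\bibitem[Gr3]{Gr3} M. Gromov, {\em No metrics with positive scalar curvatures on aspherical 5-manifolds}, arXiv:2009.05332.

\bibitem[GL]{GL} M. Gromov, H. B. Lawson, {\em Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983), 83--196.

\bibitem[Gu1]{Gu1} L. Guth, {\em Lipschitz maps from surfaces}, Geom. Funct. Anal. 15 (2005), 1052--1099.

\bibitem[Gu2]{Gu2} L. Guth, {\em Volumes of balls in large Riemannian manifolds}, Ann. of Math. (2) 173 (2011), 51--76.

\bibitem[Gu3]{Gu3} L. Guth, {\em Volumes of balls in Riemannian manifolds and Uryson width}, J. Topol. Anal. 9 (2017), 195--219.

\bibitem[LMO]{LMO} S. Lim, F. M\'emoli, O. B. Okutan, {\em Vietoris--Rips persistent homology, injective metric spaces, and the filling radius}, arXiv:2001.07588.

\bibitem[LLNR]{LLNR} Y. Liokumovich, B. Lishak, A. Nabutovsky, R. Rotman, {\em Filling metric spaces}, Duke Math. J. 171 (2022), 595--632.

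\bibitem[Ma]{Ma} M. Marcinkowski, {\em Gromov positive scalar curvature conjecture and rationally inessential macroscopically large manifolds}, J. Topol. 9 (2016), 105--116.

\bibitem[Na]{Na} A. Nabutovsky, {\em Linear bounds for constants in Gromov's systolic inequality and related results}, Geom. Topol. 26 (2022), 3123--3142.

\bibitem[NRS]{NRS} A. Nabutovsky, R. Rotman, S. Sabourau, {\em Sweepouts of closed Riemannian manifolds}, Geom. Funct. Anal. 31 (2021), 721--766.

\bibitem[Pa]{Pa} P. Papasoglu, {\em Uryson width and volume}, Geom. Funct. Anal. 30 (2020), 574--587.

\bibitem[Wa]{Wa} J. J. Walsh, {\em Monotone and open mappings on manifolds. I}, Trans. Amer. Math. Soc. 209 (1975), 419--432.

\end{thebibliography}

\end{document}
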